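\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\qedd}{\hfill{\it Q.E.D.}\medskip}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{mthm}[equation]{Main Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prob}[equation]{Problem}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}
\newtheorem{rmk}[equation]{Remark}

\title{Order of Dominating Maps and Periods\\ of Hyperk\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Campana and Winkelmann attached to a compact complex manifold $X$ the infimum
$\rho(X)$ of the orders of non-degenerate meromorphic maps $\C^m\to X$.
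For k\"ahler manifolds with trivial canonical bundle the known lower bound is
$\rho(X)\ge2$, and tori and Kummer surfaces attain it. We prove that
{\it $\rho(X)\ge 8/3$ for every hyperk\"ahler manifold whose periods satisfy a
Diophantine condition, and hence for almost every K3 surface.}
In particular $\rho$ is not a deformation invariant.
We also answer a question of Campana and Winkelmann in the negative:
{\it there are projective manifolds which are dominated by $\C^n$, but by no map
of finite order.}
\end{abstract}

\section{Introduction and main results.}

Let $X$ be a connected compact complex manifold of dimension $n$, and let $\omega$
be the form of a hermitian metric on it. A meromorphic map $f:\C^m\to X$ is
{\it non-degenerate} if $df$ has rank $n$ somewhere, and $X$ is {\it dominable}
if such a map exists. Write $d^c=\frac{i}{4\pi}(\bar\partial-\partial)$ and
$\alpha=dd^c\|z\|^2$, and let $B(r)$ be the ball of radius $r$ about the origin. Put
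\begin{equation}\label{order}
E_f(r)=\frac{1}{r^{2m-2}}\int_{B(r)}f^*\omega\wedge\alpha^{m-1},\qquad
T_f(r)=\int_1^rE_f(t)\,\frac{dt}{t}.
\end{equation}
Note that $E_f(r)\le C\,T_f(2r)$ for $r\ge1$. The {\it order} of $f$ is
$\rho_f=\limsup_{r\to\infty}\log T_f(r)/\log r$. Following Campana--Winkelmann
\cite{cw} we set
$$
\rho(X)=\inf\{\rho_f:\ f:\C^m\to X\ \text{non-degenerate},\ m\ge n\}\in[0,\infty].
$$

Noguchi--Winkelmann \cite{nw} proved that $\rho(X)\ge2$ as soon as $X$ carries a
non-zero holomorphic section of some $S^l\Omega^p_X$ with $l,p>0$. By \cite{cw}
the same holds for every k\"ahler manifold which is not rationally connected.
If $X$ is k\"ahler and $K_X$ is pseudoeffective of numerical dimension $\nu$,
Campana--P\u aun \cite{cp} obtained $\rho(X)\ge2(1-\nu/n)^{-1}$.
For trivial $K_X$ each of these results gives the number $2$.

\begin{ex}\label{kummer}
A meromorphic map which is periodic under a lattice of maximal rank satisfies
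$T_f(r)=O(r^2)$. Hence $\rho(X)=2$ for complex tori and for Kummer surfaces.
\end{ex}

Elliptic and Kummer K3 surfaces were shown to be dominable by Buzzard--Lu \cite{bl}.
Xie--Zhao \cite{xz} proved that the Oka K3 surfaces are dense in moduli, and
according to the preprint \cite{oai} every K3 surface is Oka, hence dominable.
This leaves two problems about growth. The first is whether the bound $2$ is the
true value of $\rho$ for all K3 surfaces. The second, posed as Question 2 in
\cite{cw}, is whether a dominable k\"ahler manifold always has $\rho(X)<\infty$.
We show that both answers are negative.

By a {\it hyperk\"ahler manifold} we mean a simply connected compact k\"ahler
manifold $X$ such that $H^0(X,\Omega_X^2)$ is spanned by a symplectic form $\sigma$.
In dimension two these are the K3 surfaces. Fix a norm on $H_2(X,\R)$.
We call $X$ {\it Diophantine} if there are $c,\tau>0$ such that
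\begin{equation}\label{dioph}
\Bigl|\int_\gamma\sigma\Bigr|\ge c\,\|\gamma\|^{-\tau}
\qquad\text{for all non-zero }\gamma\in H_2(X,\Z)/\text{torsion}.
\end{equation}

\begin{mthm}\label{main}
Let $X$ be a Diophantine hyperk\"ahler manifold and let $f:\C^m\to X$ be a
non-degenerate meromorphic map. Then there is $c_f>0$ such that
$$
T_f(r)\ge c_f\,\frac{r^{8/3}}{(\log r)^{1/3}}\qquad\text{for all large }r.
$$
In particular $\rho(X)\ge8/3$.
\end{mthm}

By Liouville's inequality, \eqref{dioph} holds if the periods of $\sigma$ are
algebraic numbers and no non-zero $\gamma$ has period zero. It is also the typical case:

\begin{cor}\label{ae}
In the Kuranishi space of any hyperk\"ahler manifold, Lebesgue almost every point
is Diophantine and so has $\rho\ge8/3$. For K3 surfaces, $\rho=2$ on a dense subset.
Thus $\rho$ is neither upper nor lower semicontinuous in families of K3 surfaces.
\end{cor}

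The second problem is settled by a much shorter argument.

\begin{thm}\label{inf}
{\rm(i)} If $\rho(X)<\infty$, then the image of every pluricanonical map of $X$
is unirational.

{\rm(ii)} For every $n\ge2$ there is a dominable projective $n$-fold $X$ with
$\rho(X)=\infty$. For $n=3$ it can be chosen simply connected.
\end{thm}

The Main Theorem rests on an estimate for maps defined on a single ball.
For even $n$ let $\sigma_0=dz_1\wedge dz_2+\dots+dz_{n-1}\wedge dz_n$.

\begin{thm}\label{key}
Let $X$ be a Diophantine hyperk\"ahler manifold of dimension $n$. There are
$c,r_0>0$ such that, for $r\ge r_0$, every holomorphic map $f:B(r)\to X$ from the
ball in $\C^n$ with $f^*\sigma=\sigma_0$ satisfies
$$
E_f(r)\ge c\,r^{8/3}(\log r)^{-1/3}.
$$
\end{thm}

\begin{rmk}
To our knowledge Theorem \ref{main} gives the first k\"ahler manifolds of Kodaira
dimension zero with $\rho>2$. We do not determine $\rho$ for them, and we do not
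know whether it is finite.

The estimate of pulled back tensors by the sub-mean value inequality, used in
\S2.4 and \S3, is the method of \cite{nw}. Formula \eqref{bochner} is the classical
Bochner formula. Integrating it over the source is in the spirit of McQuillan's
tautological inequality \cite{mq}. The error term contains $\log|df|$, which the
periods of $X$ allow us to control (Lemma \ref{disc}).
\end{rmk}

\section{Proof of the Main Theorem.}

Changing $\omega$ changes $E_f$ only by a bounded factor. By Yau's theorem we may
therefore take $\omega$ to be a Ricci-flat k\"ahler form. Then $\sigma$ is parallel
and the holonomy group is $\mathrm{Sp}(n/2)$, which acts irreducibly on the
holomorphic tangent space $T_X$ (see \cite{be}). Consequently $v\mapsto\iota_v\sigma$
is a constant multiple of an isometry $T_X\to T_X^*$. We rescale $\sigma$ so that it
is an isometry; in Theorem \ref{key} this amounts to a fixed dilation of the source.
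In \S\S2.1--2.3 the letters $c,C$ denote positive constants which depend only on
$(X,\omega,\sigma)$.

\subsection{An arithmetic estimate for discs.}

We use two standard facts about holomorphic curves of small area
(\cite{ms}, Lemmas 4.3.1 and 4.7.3). There is $\varepsilon_0>0$ with the following
properties.
\begin{itemize}
\item[(a)] If a holomorphic map $F:\{|\zeta|<t\}\to X$ has area at most
$\varepsilon_0$, then $|F'(0)|\le C/t$.
\item[(b)] If $L\ge2$ and a holomorphic map $F:\{te^{-L}<|\zeta|<te^{L}\}\to X$ has
area at most $\varepsilon_0$, then the image of the circle $|\zeta|=t$ has length at
most $Ce^{-L/2}$.
\end{itemize}

\begin{lem}\label{disc}
Let $X$ be Diophantine and let $F$ be a holomorphic map from a neighbourhood of the
closed unit disc to $X$. Put $A(t)=\int_{|\zeta|<t}F^*\omega$. If $D\ge3$ and
$\int_0^1A(t)\,dt/t\le D$, then
$$
\log|F'(0)|\le C\sqrt{D\log D}.
$$
\end{lem}

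{\it Proof.} The function $a(s)=A(e^{-s})$ is continuous and non-increasing, and
$\int_0^\infty a(s)\,ds\le D$. In particular $a(1)\le D$. If $a(1)\le\varepsilon_0$,
the assertion follows from (a). Otherwise choose $d>1$ with $a(d)=\varepsilon_0$.
By (a) we have $|F'(0)|\le Ce^d$, so it is enough to bound $d$.

Let $L=C_1\log D$, where $C_1\ge2$ is a large constant. We claim that
\begin{equation}\label{gain}
a(s-L)-a(s+L)>\varepsilon_0\qquad\text{whenever }\ 1\le s-L,\ \ s+L\le d.
\end{equation}
Suppose this fails for some $s$. By (b) the image of the circle $|\zeta|=e^{-s}$ has
length at most $Ce^{-L/2}$. It lies in a coordinate ball, where it bounds a disc $N$
of area at most $Ce^{-L}$. Together with $F(\{|\zeta|\le e^{-s}\})$ the disc $N$ forms
a cycle. Let $\gamma\in H_2(X,\Z)$ be its class. For large $C_1$ we have
$$
\int_\gamma\omega\ge a(s)-Ce^{-L}\ge\varepsilon_0/2,
$$
so $\gamma$ is not torsion. The area of the cycle is at most $D+1$. Integrating
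fixed closed forms over it gives $\|\gamma\|\le CD$. Finally $F^*\sigma=0$, so only
$N$ contributes to the period, and $|\int_\gamma\sigma|\le Ce^{-L}$. Now \eqref{dioph}
yields $cD^{-\tau}\le CD^{-C_1}$. Since $D\ge3$, this is false if $C_1$ is large.
This proves \eqref{gain}.

Let $1\le s\le d$ and let $j$ be the integral part of $(d-s)/(2L)$. Applying
\eqref{gain} $j$ times, we get
$$
a(s)\ge a(d-2Lj)\ge(j+1)\varepsilon_0\ge\varepsilon_0\,\frac{d-s}{2L}.
$$
Integration over $[1,d]$ gives $D\ge\varepsilon_0(d-1)^2/(4L)$. Hence
$d\le C\sqrt{D\log D}$. \qedd

\subsection{A geometric estimate for line fields.}

The next lemma says that a line field on an unramified domain over $X$ cannot be
almost parallel. It does not use \eqref{dioph}.

\begin{lem}\label{hol}
Let $f:U\to X$ be a local biholomorphism, and give $U$ the metric $f^*\omega$ with
volume form $dV$. Let $P$ be the orthogonal projection of $T_U$ onto a smooth complex
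line subbundle. Then every smooth real function $\varphi$ with compact support in $U$
satisfies
$$
\int_U\varphi^2\,dV\le C\int_U\bigl(\varphi^2|\nabla P|^2+|\nabla\varphi|^2\bigr)dV .
$$
\end{lem}

{\it Proof.} Let $\Theta_j$ be the $j$-th covariant derivative of the curvature,
regarded as a tensor with values in the endomorphisms of the holomorphic tangent
bundle. Put $S_j=[\Theta_j,P]$.

A Ricci-flat metric is real analytic \cite{dk}. Therefore the values of all the
$\Theta_j$ at any one point of $X$ span the holonomy algebra
(\cite{kn}, Chap.~II, \S10 and Chap.~III, \S9). This algebra leaves no complex line
invariant. So for each line in $T_X$ some $\Theta_j$ fails to commute with the
projection onto it. The space of these lines is compact, so there is an integer $N$,
depending only on $(X,\omega)$, with
\begin{equation}\label{pointwise}
\sum_{j=0}^N|S_j|^2\ge c\qquad\text{on }U.
\end{equation}
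For $j\le N$ we also have $|S_j|\le C$ and $|\nabla S_j|\le C(1+|\nabla P|)$.

Using $L^2$-norms on $U$, set
$$
a=\|\varphi\nabla P\|+\|\nabla\varphi\|,\qquad b=\|\varphi\|,\qquad s_j=\|\varphi S_j\|.
$$
The Ricci identity reads $S_0=d^\nabla(\nabla P)$. Integration by parts gives
$$
s_0^2=\int_U\bigl\langle(d^\nabla)^*(\varphi^2S_0),\nabla P\bigr\rangle\,dV
\le C(ab+a^2).
$$
Next, $S_{j+1}=\nabla S_j-[\Theta_j,\nabla P]$. For $j<N$ it follows that
$$
s_{j+1}^2=\int_U\bigl\langle\nabla^*(\varphi^2S_{j+1}),S_j\bigr\rangle\,dV
-\int_U\varphi^2\bigl\langle S_{j+1},[\Theta_j,\nabla P]\bigr\rangle\,dV
\le C(bs_j+ab).
$$
Suppose that $b>0$ and $a\le\eta b$ with $0<\eta\le1$. By induction
$s_j^2\le C\eta^{1/2^j}b^2$ for $j\le N$. Then \eqref{pointwise} gives
$c\le C\eta^{1/2^N}$, which bounds $\eta$ from below. Hence $b\le Ca$. \qedd

\subsection{Proof of Theorem \ref{key}.}

Since $\sigma_0$ is non-degenerate, $f$ is a local biholomorphism. Thus $g=f^*\omega$
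is a Ricci-flat k\"ahler metric on $B(r)$. On $X$ the form $\omega^n$ is a constant
multiple of $(\sigma\wedge\bar\sigma)^{n/2}$. Hence the volume form $dV$ of $g$ is a
fixed multiple of Lebesgue measure. Below, norms and gradients refer to $g$, and
$\Delta=\sum g^{j\bar k}\partial_j\bar\partial_k$.

Contraction with $\sigma_0$ is an isometry for $g$, and it takes the vectors
$\partial_j=\partial/\partial z_j$ to the forms $dz_k$, up to order and sign. Therefore
\begin{equation}\label{h}
h:=\sum_j|\partial_j|^2=\sum_j|dz_j|^2 .
\end{equation}
From $1=dz_1(\partial_1)\le|dz_1|\,|\partial_1|$ we obtain
\begin{equation}\label{two}
h^{-1}\le|\partial_1|^2\le h,\qquad h\ge1 .
\end{equation}
Put $\Lambda=E_f(r)$. Then $\int_{B(r)}h\,dV$ is a fixed multiple of
$\Lambda r^{2n-2}$, and so $\Lambda\ge cr^2$. We may assume that $\Lambda\le r^3$.

\medskip
{\bf (1) A potential.} There is a smooth function $u$ on $B(r/2)$ with
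\begin{equation}\label{pot}
dd^cu=g,\qquad u\le0,\qquad\int_{B(r/2)}|u|\,dV\le C\Lambda r^{2n}.
\end{equation}
We recall the standard argument. After a dilation, $g$ becomes a closed positive form
$\theta$ of mass $\Lambda$ on $B(1)$. Let $u_0$ be the Newtonian potential of the
trace of $\theta$, cut off outside $B(0.9)$. Its $L^1$-norm on $B(1)$ is at most
$C\Lambda$. On $B(0.9)$ the form $\theta-dd^cu_0$ is closed and trace-free, so its
coefficients are harmonic. They are $O(\Lambda)$ as distributions, hence in every
$C^k$-norm on $B(0.8)$. Thus $\theta-dd^cu_0=dd^cu_1$ on $B(0.7)$ with
$|u_1|\le C\Lambda$. The plurisubharmonic function $u_0+u_1$ is at most $C\Lambda$ on
$B(1/2)$. Subtracting this constant and undoing the dilation gives \eqref{pot}.

By \eqref{pot} we can choose $M=C_2\Lambda$ so that $u\ge-M$ on at least half of the
volume of $B(r/8)$. We take $r_0$ so large that $M\ge3$ and $r\ge8$.

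\medskip
{\bf (2) The size of the derivative.} Let $z\in\overline{B(r/4)}$ satisfy
$u(z)\ge-2M$. Let $F$ be the restriction of $f$ to the unit disc centred at $z$ in one
of the coordinate directions. By Jensen's formula,
$$
\int_0^1A(t)\,\frac{dt}{t}
=\frac12\bigl(\text{mean of $u$ on the boundary circle}-u(z)\bigr)\le M .
$$
Lemma \ref{disc} gives $\log h(z)\le C\sqrt{M\log M}$. In view of \eqref{two}, the
function $\ell=\log|\partial_1|^2$ satisfies
\begin{equation}\label{ell}
|\ell|\le C\sqrt{\Lambda\log r}\qquad\text{on }\ \overline{B(r/4)}\cap\{u\ge-2M\}.
\end{equation}

\medskip
{\bf (3) A cut-off function.} Let $\chi$ be a dilate of a fixed smooth function, with
$0\le\chi\le1$, equal to $1$ on $B(r/8)$ and supported in $B(r/4)$. Fix a smooth
function $\psi:\R\to[0,1]$ which is $0$ on $(-\infty,-2]$ and $1$ on $[-1,\infty)$. Set
$$
\varphi=\chi\cdot\psi(u/M).
$$
The choice of $M$ ensures that
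\begin{equation}\label{vol}
\int\varphi^2\,dV\ge c\,r^{2n}.
\end{equation}
We claim that
\begin{equation}\label{cut}
\int\bigl(|\nabla\varphi|^2+|\Delta(\varphi^2)|\bigr)dV\le C\Lambda r^{2n-4}.
\end{equation}
Indeed, \eqref{h} shows that $|\nabla\chi|^2+|\Delta(\chi^2)|\le Ch/r^2$, and the
integral of the right side over $B(r)$ is at most $C\Lambda r^{2n-4}$.
Since $\Delta u$ is a positive constant, we have
$\Delta e^{u/M}\ge c\,e^{u/M}|\nabla u|^2/M^2$. As $u\le0$, this implies
$$
\int_{\{u\ge-2M\}}\chi^2\,\frac{|\nabla u|^2}{M^2}\,dV
\le C\int\chi^2\Delta e^{u/M}\,dV
=C\int e^{u/M}\Delta(\chi^2)\,dV\le C\Lambda r^{2n-4}.
$$
The term of $\Delta(\varphi^2)$ which contains $\Delta u$ contributes at most
$Cr^{2n}/M$. This is at most $C\Lambda r^{2n-4}$, because $\Lambda\ge cr^2$. The mixed
terms are bounded by the Cauchy--Schwarz inequality. This proves \eqref{cut}.

\medskip
{\bf (4) Conclusion.} Let $P$ be the orthogonal projection onto the line bundle
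spanned by the holomorphic vector field $\partial_1$. The form $dd^c\ell$ is minus the
curvature of this line bundle. By the curvature formula for holomorphic subbundles,
its trace is the sum of a Ricci term and the squared norm of the second fundamental
form. The Ricci term vanishes, so
\begin{equation}\label{bochner}
\Delta\ell=\frac{|(1-P)\nabla\partial_1|^2}{|\partial_1|^2}\ge c\,|\nabla P|^2 .
\end{equation}
We multiply by $\varphi^2$ and integrate by parts. Using \eqref{ell} and \eqref{cut},
we find
$$
\int\varphi^2|\nabla P|^2\,dV\le C\int\ell\,\Delta(\varphi^2)\,dV
\le C\sqrt{\Lambda\log r}\;\Lambda r^{2n-4}.
$$
Lemma \ref{hol}, together with \eqref{vol} and \eqref{cut}, now gives
$$
r^{2n}\le C\,\Lambda^{3/2}(\log r)^{1/2}\,r^{2n-4}.
$$
This means that $\Lambda\ge c\,r^{8/3}(\log r)^{-1/3}$. \qedd

\subsection{Proof of the Main Theorem \ref{main}.}

From here on, constants may depend on $f$. A compact curve in $X$ would give a
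non-torsion class with period zero, so by \eqref{dioph} there is none.
Resolve the indeterminacy of $f$ locally by blow-ups. The fibres of the resolution
are connected and projective, and a non-constant holomorphic image of such a fibre
contains a curve. Hence each fibre is mapped to a point, and $f$ is holomorphic.

Every coefficient $a$ of the holomorphic form $f^*\sigma$ satisfies $|a|\le C|df|^2$.
If some $a$ is not constant, Cauchy's estimates show that the mean of $|a|$ over
$B(r)$ is at least $cr$ for $r\ge1$. Then $E_f(r)\ge cr^3$, which is more than we need.

Otherwise $f^*\sigma$ has constant coefficients. Its rank is $n$, since $f$ is
non-degenerate. A linear change of coordinates affects the desired estimate only
through the constant. So we may assume that $f^*\sigma=\sigma_0(z')$, where
$z=(z',z'')\in\C^n\times\C^{m-n}$. Theorem \ref{key} then applies to $f(\cdot,z'')$
for every $z''$. Integrating over $\|z''\|<r$, we obtain
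$$
E_f(2r)\ge c\,r^{8/3}(\log r)^{-1/3}\qquad(r\ge r_0).
$$
Since $E_f(2r)\le C\,T_f(4r)$, the theorem follows. \qedd

\subsection{Proof of Corollary \ref{ae}.}

Let $b=b_2(X)$. By the local Torelli theorem \cite{be}, the period map identifies the
Kuranishi space with an open subset of a smooth quadric in $\PP(H^2(X,\C))$.
In suitable linear coordinates the period point is locally
$$
\sigma(t)=\bigl(1,t_1,\dots,t_{b-2},\textstyle\sum t_j^2\bigr),
$$
where $t$ runs over a ball $W\subset\C^{b-2}$. The linear map which sends
$\gamma\in H_2(X,\C)$ to the polynomial $p_\gamma(t)=\int_\gamma\sigma(t)$ is
injective. Hence $\sup_W|p_\gamma|\ge c\|\gamma\|$.

The Remez inequality of Brudnyi--Ganzburg \cite{bg} states that
$$
\sup_W|Q|\le C\bigl(\mathrm{vol}\,W/\mathrm{vol}\,Z\bigr)^k\sup_Z|Q|
$$
for real polynomials $Q$ of degree at most $k$ and measurable sets $Z\subset W$.
Taking $Q=|p_\gamma|^2$ and $k=4$, we see that
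$\{|p_\gamma|\le\varepsilon\|\gamma\|\}$ has volume at most $C\varepsilon^{1/2}$.
With $\varepsilon=\|\gamma\|^{-2b-2}$ these volumes are summable over the non-zero
lattice points. By the Borel--Cantelli lemma, almost every $t$ satisfies
$|p_\gamma(t)|>\|\gamma\|^{-2b-1}$ for all but finitely many $\gamma$. Moreover, for
almost every $t$ no $p_\gamma(t)$ with $\gamma\ne0$ vanishes. This gives \eqref{dioph}
with $\tau=2b+1$.

Kummer surfaces are dense in the Kuranishi space of any K3 surface
(\cite{bhpv}, Chap.~VIII). The remaining assertions therefore follow from
Example \ref{kummer}. \qedd

\section{Proof of Theorem \ref{inf}.}

{\bf (1) Proof of {\rm(i)}.} Let $f:\C^m\to X$ be non-degenerate and of finite order.
After permuting the coordinates we may assume that the Jacobian of $f$ with respect to
$z_1,\dots,z_n$ does not vanish identically. For $s\in H^0(X,K_X^l)$ let $a_s$ be the
coefficient of $(dz_1\wedge\dots\wedge dz_n)^{\otimes l}$ in $f^*s$. It is an entire
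function, because the indeterminacy set has codimension at least two.

The function $|a_s|^{2/(nl)}$ is plurisubharmonic and is bounded by $C|df|^2$.
The sub-mean value inequality gives
$$
\sup_{B(r)}|a_s|^{2/(nl)}\le Cr^{-2}E_f(2r)\le C\,T_f(4r)\qquad(r\ge1).
$$
Hence $a_s$ is a polynomial. For non-zero $s'$ we have $(s/s')\circ f=a_s/a_{s'}$.
So the composition of $f$ with the $l$-th pluricanonical map is rational.
Since the image of $f$ contains an open set, this composition dominates the
pluricanonical image of $X$.

\medskip
{\bf (2) Proof of {\rm(ii)}.} Let $Y$ be an abelian variety of dimension $n-1$, or a
projective Kummer surface if $n=3$. Let $q:\C^{n-1}\to Y$ be the natural meromorphic
map. Take a very ample line bundle $L$ on $Y$ and general sections
$g_2\in H^0(Y,L^4)$, $g_3\in H^0(Y,L^6)$. Consider the Weierstrass fibration
$\pi:X\to Y$ defined by
$$
y^2=4x^3-g_2x-g_3 .
$$
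By Bertini's theorem $X$ is a projective manifold, and adjunction gives
$K_X=\pi^*(K_Y\otimes L)=\pi^*L$. The canonical image of $X$ is thus $Y$, which is not
unirational. By (i) we have $\rho(X)=\infty$.

To see that $X$ is dominable, we use the exponential maps of the fibres, as
Buzzard--Lu \cite{bl} do for elliptic surfaces. Trivialize $L$ by a rational section,
so that $g_2\circ q$ and $g_3\circ q$ become meromorphic functions on $\C^{n-1}$.
Choose an entire function $k\not\equiv0$ such that
$$
G_2=k^4\cdot(g_2\circ q),\qquad G_3=k^6\cdot(g_3\circ q)
$$
are entire. The Weierstrass sigma function is entire in its argument and its two
invariants jointly \cite{we}. Hence $\wp(w;G_2(z),G_3(z))$ is meromorphic in
$(z,w)\in\C^n$. The formulas
$$
x=k^{-2}\wp(w;G_2,G_3),\qquad y=k^{-3}\wp'(w;G_2,G_3)
$$
define a meromorphic map $\C^n\to X$ lying over $q$. It is non-constant in $w$, and
so it is non-degenerate.

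Finally let $Y$ be a Kummer surface. As $\pi$ has a section, $\pi_1(X)$ is an
extension of $\pi_1(Y)=1$ by the image of the fundamental group of a general fibre.
The ample curves $g_2=0$ and $g_3=0$ meet. The fibre over a common point is a cuspidal
cubic, which has a simply connected neighbourhood in $X$. This neighbourhood contains
general fibres, so $\pi_1(X)=1$. \qedd

\section{Problems.}

The manifolds in Theorem \ref{inf} have positive Kodaira dimension. For K3 surfaces
Question 2 of \cite{cw} remains open, and we have no reason to think that the exponent
$8/3$ is optimal.

\begin{prob}
Is there a Diophantine K3 surface which receives a non-degenerate holomorphic map
of finite order from $\C^2$?
\end{prob}

A Diophantine manifold contains no curves, so our result says nothing about projective
K3 surfaces. On these, rational curves make Lemma \ref{disc} fail, and they also allow
a meromorphic map to have points of indeterminacy.

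\begin{prob}
Is $\rho(X)>2$ for a very general projective K3 surface $X$?
\end{prob}

\end{document}
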